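# Non-simplicity of Hamiltonian homeomorphism groups in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the group of Hamiltonian homeomorphisms is not simple for a large class of closed symplectic four-manifolds. The class contains the standard $T^4$, the monotone $S^2\times S^2$, and every closed symplectic four-manifold with rational symplectic class and $b_2\ge3$. The same holds, with compact supports, for every open symplectic four-manifold that contains a closed symplectic surface. The reason is different from the one known on surfaces: in dimension four, Hamiltonian homeomorphisms fail to fragment.

## 1. Introduction

For a closed connected symplectic manifold $(M,\omega)$, let $\overline{\mathrm{Ham}}(M)$ and $\mathrm{Sympeo}(M)$ be the $C^0$-closures of $\mathrm{Ham}(M)$ and $\mathrm{Symp}(M)$ in $\mathrm{Homeo}(M)$. Banyaga [Ba] proved that $\mathrm{Ham}(M)$ is simple. Is $\overline{\mathrm{Ham}}(M)$ simple?

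The two-dimensional case of this question motivated the theory of continuous Hamiltonian flows of Oh and Müller [OM], whose basic uniqueness theorem was proved by Buhovsky and Seyfaddini [BS].

### Previous results

Fathi [Fa] proved that in dimension at least three the analogous group of volume-preserving homeomorphisms, the kernel of mass flow, is simple.

In dimension two, $\overline{\mathrm{Ham}}$ is not simple. Cristofaro-Gardiner, Humilière and Seyfaddini proved this for the disc and the sphere [CHS1, CHS2], and with Mak and Smith for all compact surfaces [CHMSS1]; see also [PS]. The proofs rest on spectral invariants that recover the Calabi invariant asymptotically, a so-called Weyl law.

To my knowledge, the question has not been decided for any symplectic manifold of dimension greater than two. Mak, Seyfaddini and Smith [MSS] explain that non-simplicity for the ball would follow from a higher-dimensional Weyl law, which is not available.

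Fragmentation holds for Hamiltonian homeomorphisms of surfaces, with quantitative $C^0$ control [Fa, EPP, Sey, Ser]. Alizadeh [Al] proved a fragmentation lemma for Hamiltonian diffeomorphisms of $D^2\times D^2$.

### New results

Fix a Riemannian distance on $M$ and put $\|\varphi\|=\sup_z d(\varphi(z),z)$. For an open set $U$, let $\overline{\mathrm{Ham}}(U)$ be the closure of $\mathrm{Ham}_c(U)$ in $\mathrm{Homeo}(M)$. Let $\mathrm{Frag}_r(M)$ be the group generated by all $\overline{\mathrm{Ham}}(U)$ with $\operatorname{diam}U<r$, and put
$$\mathrm{Frag}(M)=\bigcap_{r>0}\mathrm{Frag}_r(M).$$

**Theorem A.** *Let $(M,\omega)$ be a closed connected symplectic four-manifold such that*
$$\text{there is a nonzero class }\alpha\in H_2(M;\mathbb Q)\text{ with }\ \omega(\alpha)=c_1(\alpha)=0.\tag{H}$$
*Then $\mathrm{Frag}(M)$ is a normal subgroup of $\mathrm{Sympeo}(M)$ that contains $\mathrm{Ham}(M)$ and is meagre in $\overline{\mathrm{Ham}}(M)$. Moreover, some continuous one-parameter subgroup of $\overline{\mathrm{Ham}}(M)$ is not contained in $\mathrm{Frag}(M)$.*

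*In particular, $\overline{\mathrm{Ham}}(M)$ is not simple. Neither are the identity path components of $\overline{\mathrm{Ham}}(M)$ and $\mathrm{Sympeo}(M)$.*

Condition (H) holds in each of the following cases.

* The class $[\omega]$ is rational and $b_2\ge3$. This includes every smooth complex projective surface with $b_2\ge3$, with its Fubini–Study form.
* $M$ contains a closed oriented Lagrangian surface that is nonzero in rational homology. This includes the standard $T^4$, the monotone $S^2\times S^2$, and every $M$ containing a Lagrangian sphere.

For open $M$, let $\overline{\mathrm{Ham}}_c(M)$ be the union of the groups $\overline{\mathrm{Ham}}(W)$ over relatively compact open sets $W$. Here (H) is not needed.

**Theorem B.** *If a connected open symplectic four-manifold $M$ contains a closed embedded symplectic surface, then $\overline{\mathrm{Ham}}_c(M)$ is not simple.*

By Donaldson's theorem [Do], this applies to every closed connected symplectic four-manifold with a point removed.

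Both theorems come from a local rigidity statement. Write points of $\mathbb R^2\times\mathbb R^2$ as $(x,w)$ with $w=(q,p)$, use the product symplectic form, and put $Q_s=(-s,s)^2$. Recall that $\mathrm{Cal}(\varphi_H^1)=\int_0^1\!\int H_t\,\omega\,dt$ for a compactly supported Hamiltonian on a disc.

**Theorem C.** *Let $D\subset\mathbb R^2$ be an open round disc of area $A$, let $f\in\mathrm{Ham}_c(D)$, and let $\rho>0$. Suppose that $G_n$ are compactly supported symplectomorphisms of $D\times Q_{10\rho}$ such that*

1. *each $G_n$ changes each of the coordinates $q,p$ by at most $\rho$;*
2. *$G_n\to f\times\mathrm{id}$ uniformly on $D\times Q_{3\rho}$.*

*Then $|\mathrm{Cal}(f)|\le400A\rho^2$.*

A map $f$ with tiny support can have huge Calabi invariant. So a $C^0$-small symplectic embedding in dimension four need not have a $C^0$-small compactly supported extension, even among $C^0$-limits of symplectomorphisms. This contrasts with the Edwards–Kirby theorem for homeomorphisms [EK].

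We do not decide simplicity for the four-ball, for closed manifolds violating (H) such as $\mathbb CP^2$, or in dimension at least six. We also do not decide whether the Oh–Müller group is a proper subgroup of $\overline{\mathrm{Ham}}(M)$.

### Strategy and sources of ideas

The difficulty in Theorem C is that the error $(f\times\mathrm{id})^{-1}G_n$ is an arbitrary $C^0$-small map in four dimensions, while the Calabi invariant is not $C^0$-continuous. We compactify $D$ to a sphere and use a conjugation to remove the error near a symplectic disc that fills almost the whole sphere. We then use the error as a gluing map to build a ruled four-manifold. Holomorphic spheres reduce the problem to area-preserving maps of $S^2$, where the two-dimensional Weyl law applies.

The homeomorphisms that fail to fragment are infinite twists around a symplectic surface. From a fragmentation of a small twist we construct maps $G_n$ that contradict Theorem C. A Baire category argument finishes the proof.

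Localizing by comparison with a conjugate is a classical device, and a linear version of it is used in [BS]. The gluing, and the use of immersed punctured surfaces, are inspired by Kirby's torus trick [Ki] and by Guth [Gu]. The flexibility of symplectic discs was exploited in $C^0$ symplectic geometry by Buhovsky and Opshtein [BO].

## 2. Quoted results

Besides Moser's argument and the standard neighbourhood theorems, we use the following results.

**Link quasimorphisms** ([CHMSS1, Theorems 7.6 and 7.7 and §7.3], summarized in [CHMSS2, §§1.2 and 2.2]). Let $S$ be the two-sphere of area $1$. There are homogeneous quasimorphisms $\mu_k:\mathrm{Ham}(S)\to\mathbb R$, $k\ge1$, with the following properties. Put $\nu_k=\mu_k-\mu_1$.

* **(Q1)** If $H\ge0$, then $\mu_k(\varphi_H^1\psi)-\mu_k(\psi)\ge-\int_0^1\!\int_SH_t\,\omega\,dt$ for all $\psi$.
* **(Q2)** If $\psi$ is supported in a disc of area less than $1/(k+1)$, then $\nu_k(\psi)=0$.
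* **(Q3)** If $f$ is supported in an open hemisphere, then $\nu_k(f)\to\mathrm{Cal}(f)$ as $k\to\infty$.

Property (Q1) is the monotonicity property in those papers, applied to concatenated Hamiltonians. Homogeneous quasimorphisms are invariant under conjugation, and every symplectomorphism of $S$ is Hamiltonian.

**Rulings** ([Gr1, Mc]; see [MS, Proposition 9.4.4]). Let $X$ be a closed connected symplectic four-manifold with no symplectic sphere of square $-1$. Suppose a class of square zero is represented by an embedded symplectic sphere. Then, for every compatible almost complex structure $J$, the $J$-holomorphic spheres in this class are the fibres of a smooth fibration of $X$ over a closed surface.

**Bishop's theorems** ([Bi]; see [Ch]). In a Kähler manifold, a sequence of closed analytic curves of bounded area has a subsequence converging to a positive integral combination of analytic curves. The convergence holds as currents, and the supports converge locally in the Hausdorff sense. Also, a closed analytic curve of finite area in the complement of a proper analytic subset has analytic closure.

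**Donaldson's surfaces** [Do]. Let $\omega'$ be a symplectic form with rational class on a closed four-manifold, and let $J'$ be compatible with it. Suitable large multiples of $[\omega']$ are Poincaré dual to embedded surfaces whose tangent planes are arbitrarily close to $J'$-complex lines.

**Smooth fragmentation** [Ba]. Given an open cover of $W$, every element of $\mathrm{Ham}_c(W)$ is a product of elements of groups $\mathrm{Ham}_c(U)$ with $U$ in the cover.

## 3. Proof of Theorem C

Both sides of the inequality scale in the same way under dilations of $\mathbb R^4$. We may therefore assume that $A=1/2$, and identify $D$ with an open hemisphere of $S$. Extend $f$ and $G_n$ by the identity, and put
$$h_n=(f^{-1}\times\mathrm{id})\circ G_n\in\mathrm{Symp}(S\times\mathbb R^2).$$
Let $U=S\setminus\overline D$. Then $h_n$ is the identity on $U\times\mathbb R^2$ and equals $f^{-1}\times\mathrm{id}$ outside $S\times Q_{10\rho}$. Also $h_n\to\mathrm{id}$ uniformly on $S\times Q_{3\rho}$. We write $\Omega$ for the symplectic form on $S\times\mathbb R^2$ and on its quotients.

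Fix $k\ge2$. We will prove that
$$|\nu_k(f)|\le192\rho^2.\tag{1}$$
The theorem then follows from (Q3), since $192\rho^2=384A\rho^2$.

### Step 1. Removing the error near a large disc

Choose a closed round disc $E=\{|x|\le b\}$ in a Darboux chart of $S$, with centre in $U$ and area greater than $k/(k+1)$.

**Lemma 3.1.** *There is $\theta\in\mathrm{Ham}_c(S\times Q_\rho)$ with $\theta(E\times\{0\})\subset U\times Q_\rho$.*

*Proof.* Choose an integer $l$ with $b/\sqrt l<\rho$. In complex coordinates, consider the holomorphic embeddings of the closed unit disc
$$e_t(z)=\Big(b\cos t\cdot z,\ \frac{b\sin t}{\sqrt l}\,z^l\Big),\qquad0\le t\le t_1<\pi/2 .$$
Their images lie in $E\times Q_\rho$ and all have area $\pi b^2$. The first image is $E\times\{0\}$. The last lies in $U\times Q_\rho$ if $t_1$ is close to $\pi/2$.

After a radial reparametrization, $e_t^*\Omega$ is independent of $t$. The one-form $\Omega(\partial_te_t,de_t\,\cdot)$ on the disc is then closed, so it equals $dF_t$ for some function $F_t$. Extend $F_t$ to a compactly supported function $H_t$ on $S\times Q_\rho$ whose full differential along the embedded disc is $\Omega(\partial_te_t,\cdot)$. The flow of $H_t$ carries $e_0$ to $e_t$. ∎

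Choose $0<\eta<\rho/2$ such that $\theta(E\times Q_{2\eta})\subset U\times Q_\rho$. Neither $\theta$ nor $\eta$ depends on $n$. For a sufficiently large $n$, the map $h=\theta^{-1}h_n\theta$ therefore has these properties:

* **(a)** $h$ is the identity on $E\times Q_{2\eta}$;
* **(b)** on $S\times Q_{3\rho}$, it changes $q$ and $p$ by less than $\eta$;
* **(c)** outside $S\times Q_{3\rho}$, it equals $h_n$.

For (c), note that by hypothesis 1 a point outside $S\times Q_{3\rho}$ and its image under $h_n$ both lie outside the support of $\theta$. In particular, $h$ changes $q$ by at most $\rho$ everywhere.

### Step 2. A ruled four-manifold

Since $h=f^{-1}\times\mathrm{id}$ for $|p|\ge10\rho$, we may regard $h$ as a symplectomorphism of
$$\widehat X=S\times\mathbb R\times(\mathbb R/24\rho\mathbb Z).$$
Let $T$ be translation by $3\rho$ in the $q$ direction, and put $\gamma=T\circ h$. The map $\gamma$ increases $q$ by an amount in $[2\rho,4\rho]$. It therefore generates a free, properly discontinuous action, and every orbit meets $\{0\le q<4\rho\}$. Thus
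$$X=\widehat X/\langle\gamma\rangle$$
is a closed symplectic manifold with
$$\operatorname{vol}X=\int_X\Omega^2/2\le96\rho^2.\tag{2}$$

Its universal cover is $S\times\mathbb R^2$, and $\pi_1(X)=\mathbb Z^2$. The group $\pi_2(X)$ is generated by the class $[S]$, which has square zero. So the theorem on rulings applies to $[S]$, and the base of each ruling is a torus.

Call a closed connected embedded hypersurface $Y\subset X$ *ruled* if it is fibred over a circle by symplectic spheres of class $[S]$, and a generator of $\pi_1(Y)$ maps to $\gamma\in\pi_1(X)$. The characteristic foliation of $Y$ is transverse to these spheres. Its first return map in the direction of $\gamma$ defines a conjugacy class $\mathrm{hol}(Y)$ in $\mathrm{Ham}(S)$.

For example, the image $Y_\infty$ of $\{p=12\rho\}$ is ruled, and $\mathrm{hol}(Y_\infty)$ is the class of $f$.

**Lemma 3.2.** *If $Y$ and $Y'$ are disjoint ruled hypersurfaces, then for every $i\ge1$*
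$$|\mu_i(\mathrm{hol}\,Y)-\mu_i(\mathrm{hol}\,Y')|\le\operatorname{vol}X .$$

*Proof.* Choose a compatible $J$ that makes the spheres of $Y$ and $Y'$ holomorphic. In the resulting ruling, $Y$ and $Y'$ are the preimages of disjoint embedded circles in the class $\gamma$. Choose coordinates $(t,s)\in(\mathbb R/\mathbb Z)^2$ on the base in which these circles are $\{s=0\}$ and $\{s=1/2\}$.

Pull the ruling back to $\mathbb R^2$. Trivialize it by symplectic parallel transport, first along $\{t=0\}$ and then in the $t$ direction. In this trivialization
$$\Omega=\omega_S+\lambda\wedge ds+c\,dt\wedge ds,$$
where $c$ is a function and $\lambda$ is a family of one-forms on $S$ that vanishes for $t=0$. Since $\Omega^2/2=c\,\omega_S\wedge dt\wedge ds$, the function $c$ never vanishes. Reversing $s$ if necessary, assume $c>0$.

Closedness of $\Omega$ gives $\partial_t\lambda=d_Sc$. Parallel transport along $\{t=1\}$ is therefore the flow $\varphi_H^s$ of the positive Hamiltonian $H_s=\int_0^1c\,dt$. The function
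$$m(s)=\int_0^s\!\!\int_SH_{s'}\,\omega_S\,ds'$$
increases from $0$ to $\operatorname{vol}X$ on $[0,1]$.

Let $\psi_s$ be the holonomy around the circle at height $s$. In our trivialization it is the identification of the fibre over $(1,s)$ with the fibre over $(0,s)$. This identification respects parallel transport, so $\psi_s^{-1}=\varphi_H^s\psi_0^{-1}$.

By (Q1), the function $s\mapsto\mu_i(\psi_s^{-1})+m(s)$ is nondecreasing. Its total increase on $[0,1]$ is $\operatorname{vol}X$, because $\psi_1$ is conjugate to $\psi_0$. Thus $\mu_i(\psi_{1/2}^{-1})-\mu_i(\psi_0^{-1})$ is a difference of two numbers in $[0,\operatorname{vol}X]$. ∎

It remains to find a ruled hypersurface, disjoint from $Y_\infty$, whose holonomy is supported in a small disc.

### Step 3. A product region with almost flat fibres

By (a), $\gamma=T$ on $E\times Q_{2\eta}$. So the projection of $\operatorname{int}E\times[0,3\rho]\times(-2\eta,2\eta)$ to $X$ induces a symplectic immersion
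$$\operatorname{int}E\times(\mathbb R/3\rho\mathbb Z)\times(-2\eta,2\eta)\longrightarrow X.\tag{3}$$

This immersion is injective. Suppose that $z$ and $\gamma^jz$, with $j\ge1$, both lie in $E\times[0,3\rho)\times(-2\eta,2\eta)$. By (b), $q(\gamma z)>q(z)+3\rho-\eta$. This forces $j=1$ and $q(z)<\eta$. But then (a) gives $q(\gamma z)=q(z)+3\rho\ge3\rho$, a contradiction.

We identify the domain of (3) with its image, which is disjoint from $Y_\infty$.

Identify $\operatorname{int}E$ symplectically with $\mathbb C$, equipped with a multiple of the Fubini–Study form. Write $E_R=\{|x|\le R\}$ in this new coordinate, and fix $R$ with
$$\operatorname{area}(E_R)>\frac k{k+1}>\frac12 .$$
Put $\mathbb A_s=(\mathbb R/3\rho\mathbb Z)\times[-s,s]$, with complex coordinate $w=q+ip$. For each integer $m>5R$, choose a compatible almost complex structure $J_m$ on $X$ that is the product complex structure on $E_m\times\mathbb A_\eta$ and makes the spheres of $Y_\infty$ holomorphic.

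**Lemma 3.3.** *For each $0<\varepsilon<\eta/2$ there is an $m$ with the following property. The $J_m$-fibre through any point $(x_*,w_*)\in E_{3R}\times\mathbb A_{\eta/2}$ contains the graph of a holomorphic map $u:E_{4R}\to\mathbb A_\eta$ with $u(x_*)=w_*$ and $|u-w_*|<\varepsilon$.*

*Proof.* Suppose that for every $m$ the property fails at a point $(x_m,w_m)$.

The region (3) lifts to a copy of $\mathbb C\times\mathbb R\times(-2\eta,2\eta)$ in $\widehat X$. Lift the points to a fixed compact subset of it, and pass to a subsequence so that they converge to $(x_\infty,w_\infty)$. Lift the fibres through them as well. Put $\Pi=\mathbb R\times(-\eta,\eta)$. The lifted fibres meet $\operatorname{int}E_m\times\Pi$ in closed analytic curves $C_m$ of area at most $1$.

By Bishop's compactness theorem, a subsequence converges to a positive combination $C_\infty$ of analytic curves in $\mathbb C\times\Pi$. It has area at most $1$, and its support contains $(x_\infty,w_\infty)$. By Bishop's extension theorem, its closure in $\mathbb CP^1\times\Pi$ is analytic.

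Each irreducible component of the closure projects properly to $\Pi$, so its image is a point or all of $\Pi$. The second case would give infinite area. So each component is a horizontal sphere, of area greater than $1/2$. It follows that $C_\infty=\mathbb C\times\{w_\infty\}$, with multiplicity one.

For large $m$, the part of $C_m$ in $\operatorname{int}E_{5R}\times\{|w-w_\infty|<\varepsilon/2\}$ lies in $\{|w-w_\infty|<\varepsilon/4\}$. It is therefore a finite branched cover of $\operatorname{int}E_{5R}$. Convergence as currents shows that its degree is one. So it is a holomorphic graph through $(x_m,w_m)$, contrary to our assumption. ∎

### Step 4. Flattening

Fix a smooth map $\chi:E_{3R}\to E_{3R}$ that is zero on $E_R$ and is the identity outside $E_{2R}$. Take $\varepsilon$ small, take $m$ from Lemma 3.3, and let $\pi$ be the $J_m$-ruling.

A fibre contains at most one holomorphic graph over $E_{4R}$ with values in $\mathbb A_\eta$. Indeed, two such graphs each have area greater than $1/2$. They overlap in a set of positive area, and hence coincide. Together with Lemma 3.3, this shows that for $x\in E_{3R}$ every fibre meets $\{x\}\times\mathbb A_{\eta/2}$ at most once, and transversely. So $\pi(x,\cdot)$ is an embedding of $\mathbb A_{\eta/2}$.

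Let $Y_0$ be the union of the fibres through the circle $\{0\}\times\mathbb A_0$. It is a ruled hypersurface disjoint from $Y_\infty$. Its intersection with $E_{3R}\times\mathbb A_{\eta/2}$ is exactly the union of the graphs of the maps
$$u_w(x)=\pi(x,\cdot)^{-1}\big(\pi(0,w)\big),\qquad w\in\mathbb A_0 .$$
These depend smoothly on $(x,w)$, and $w\mapsto u_w(x)$ is an embedding for each $x$. By Cauchy's estimate, $|du_w|\le\varepsilon/R$ on $E_{3R}$.

Replace the graph of each $u_w$ by the graph of $u_w\circ\chi$, and leave the rest of $Y_0$ unchanged. Call the result $Y$. It is embedded, because $w\mapsto u_w(\chi(x))$ is an embedding for each $x$, and $Y_0$ has no other points in $E_{3R}\times\mathbb A_{\eta/2}$. The modified spheres are symplectic if $\varepsilon$ was chosen small enough in terms of $E$, $R$ and $\chi$. So $Y$ is a ruled hypersurface disjoint from $Y_\infty$.

The hypersurface $Y$ contains $E_R\times\mathbb A_0$, whose characteristics are the circles $\{x\}\times\mathbb A_0$. Thus $\mathrm{hol}(Y)$ is the identity on a disc of area greater than $k/(k+1)$. By (Q2), $\nu_k(\mathrm{hol}\,Y)=0$.

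Apply Lemma 3.2 to $Y$ and $Y_\infty$, with $i=k$ and $i=1$. This gives $|\nu_k(f)|\le2\operatorname{vol}X$. By (2), we obtain (1), and Theorem C follows. ∎

## 4. Twists and a test surface

In Sections 4–6, $M$ is as in Theorem A.

### Twists around a symplectic surface

Choose a symplectic form $\omega'$ close to $\omega$, with rational class and $\omega'(\alpha)\ne0$. It has a compatible almost complex structure tamed by $\omega$, so its Donaldson surfaces are $\omega$-symplectic. Taking a component, we get a closed connected symplectic surface $\Sigma\subset M$ with $\Sigma\cdot\alpha\neq0$. After rescaling $\alpha$, we may assume that it is an integral class and that
$$N=\Sigma\cdot\alpha>0 .$$

A tubular neighbourhood of $\Sigma$ carries a Hamiltonian circle action $(R_t)_{t\in\mathbb R/\mathbb Z}$ rotating the normal discs. Its Hamiltonian $I\ge0$ vanishes exactly on $\Sigma$. Near each point of $\Sigma$ there are Darboux coordinates $(x,w)$ in which $I=\pi|x|^2$. We call such coordinates *adapted*. Fix $\varepsilon_0>0$ such that $\{I\le\varepsilon_0\}$ is a compact tube.

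Let $\mathcal A$ be the space of continuous functions $a:(0,\varepsilon_0]\to\mathbb R$ with $a(\varepsilon_0)=0$. With locally uniform convergence, it is a separable Fréchet space. Define
$$\tau(a)(z)=R_{a(I(z))}(z)\quad\text{if }0<I(z)\le\varepsilon_0,$$
and $\tau(a)(z)=z$ otherwise.

The diameters of the circle orbits tend to zero as $I\to0$. Hence $\tau:\mathcal A\to\mathrm{Homeo}(M)$ is a continuous homomorphism. Smooth functions with compact support in $(0,\varepsilon_0)$ are dense in $\mathcal A$ and give Hamiltonian diffeomorphisms. So $\tau$ takes values in $\overline{\mathrm{Ham}}(M)$.

### Making a surface symplectic

The next lemma is a case of Gromov's $h$-principle [Gr2, §3.4.2]. We include the short proof, which uses Nash's twisting method.

**Lemma 4.1.** *Let $u$ be a smooth map from a surface to a symplectic four-manifold, and let $\lambda$ be a compactly supported one-form on the surface. There are smooth maps $v$, equal to $u$ outside a fixed compact set, such that $v$ is arbitrarily $C^0$-close to $u$ and $v^*\omega$ is arbitrarily $C^0$-close to $u^*\omega+d\lambda$.*

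*Proof.* By a partition of unity, $\lambda$ is a finite sum of forms $c\,ds$. Here $(s,t)$ are coordinates on a small square whose closure is mapped by $u$ into a Darboux chart, and $c$ has compact support in the square. If $\zeta$ is a cut-off function equal to $1$ near $\operatorname{supp}c$ and $C>\max|c|$, then
$$c\,ds=\zeta^2(c+C)\,ds+\zeta^2C\,d(-s).$$
So we may assume that every summand has the form $\frac12a^2ds$, with $a$ smooth and compactly supported. We treat the summands one at a time, working in $\mathbb C^2$.

By Sard's theorem, after a $C^\infty$-small perturbation we have $u_t\ne0$ on a closed square containing $\operatorname{supp}a$. Consider the complex line bundle $(\mathbb Cu_t)^\perp$ over this square, with the unitary connection given by orthogonal projection. Choose a frame $e_1,e_2$ of it that is parallel in the $t$ direction and has $\omega(e_1,e_2)=1$. Then
$$\omega(e_i,u_t)=0,\qquad\omega(e_i,\partial_te_j)=0 .$$
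Put $v=u+n^{-1/2}a\,(\cos(ns)\,e_1+\sin(ns)\,e_2)$. These identities give
$$\omega(v_s,v_t)=\omega(u_s,u_t)-a\,a_t+O(n^{-1/2}).$$
Since $d(\frac12a^2ds)=-aa_t\,ds\wedge dt$, it suffices to take $n$ large. ∎

**Lemma 4.2.** *There exist*

* *a surface $P$ without boundary and a compact set $K\subset P$;*
* *an immersion $j:P\to\mathbb R^2$ with bounded image, which lifts to an embedding $(j,\ell):P\to\mathbb R^2\times\mathbb R$;*
* *points $y_1,\dots,y_N\in\operatorname{int}K$ with distinct images under $j$, and area-preserving local coordinates $\xi_i$ centred at them;*
* *a number $\rho>0$ and symplectic immersions $\iota_0,\iota_1:P\times Q_{8\rho}\to M$,*

*where $P$ carries the area form $\sigma$ pulled back by $j$, such that the following hold.*

1. *$\iota_0=\iota_1$ on $(P\setminus K)\times Q_{8\rho}$.*
2. *For all small $\varepsilon>0$, the image of $\iota_0$ misses $\{I\le\varepsilon\}$, and*
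$$\iota_1^{-1}\{I\le\varepsilon\}=\bigsqcup_{i=1}^N\Delta_i(\varepsilon)\times Q_{8\rho},\qquad\Delta_i(\varepsilon)=\{\pi|\xi_i|^2\le\varepsilon\}.$$
*On the $i$-th piece, $I\circ\iota_1=\pi|\xi_i|^2$.*

*Proof.* Represent $\alpha$ by a map from a closed connected oriented surface, transverse to $\Sigma$. Two intersection points of opposite sign can be removed by adding a tube along an arc in $\Sigma$. So we may assume that there are exactly $N$ intersection points $y_i$, all positive.

Fix a Darboux ball $\Theta:B^4\to M$ whose closure misses $\Sigma$. After a homotopy, some disc in the surface is mapped into this ball. Remove its interior, call the remaining compact surface $\overline P$, and let $P$ be the interior of $\overline P$.

The surface $\overline P$ is a disc with untwisted bands. Drawing it in the plane, with bands crossing over one another, gives an embedding $(j,\ell)$ with $j$ an orientation-preserving immersion. Scale $j$ down so that $\iota_0=\Theta\circ(j\times\mathrm{id})$ is defined near $\overline P\times\{0\}$, and put $v_0=\iota_0(\cdot,0)$. After a further homotopy we have a map $u:\overline P\to M$ such that:

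* $u=v_0$ near the boundary, and the cycle $u-v_0$ represents $\alpha$;
* $u^{-1}(\Sigma)=\{y_1,\dots,y_N\}$;
* near $y_i$, the map $u$ is an orientation-preserving parametrization of the disc $\{w=0\}$ in an adapted chart.

Since $\omega(\alpha)=0$, we have $\int u^*\omega=\int\sigma>0$. Choose an area form $\sigma'$ with this integral that agrees with $u^*\omega$ near the boundary and near the $y_i$. Then $\sigma'-u^*\omega=d\lambda$, with $\lambda$ compactly supported in the connected surface $P\setminus\{y_1,\dots,y_N\}$.

Apply Lemma 4.1 on that surface, with target $M\setminus\Sigma$. We obtain a map $v$ that has the three properties above and satisfies $v^*\omega>0$. By Moser's theorem, we may reparametrize $v$, by a diffeomorphism equal to the identity near the boundary, so that $v^*\omega=\sigma$. We still write $y_i$ for the intersection points. A further area-preserving reparametrization, compactly supported in $P$, makes the points $j(y_i)$ distinct. Near $y_i$, write $v=(\xi_i,0)$ in the adapted chart.

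Next consider the symplectic normal bundle of $v$. Near the boundary it is framed by $\iota_0$. The framing of $TM$ given by $\Theta$ is defined along all of $v_0$, and $T\overline P$ is framed by $j$. So the obstruction to extending the normal framing over $\overline P$ is $c_1(\alpha)=0$. Choose an extension that agrees near each $y_i$ with the framing from the adapted chart.

Extend $v$ to a map $\iota$ near $\overline P\times\{0\}$ whose normal derivative is this framing. Arrange that $\iota=\iota_0$ over a neighbourhood of the boundary, and that $\iota(y,w)=(\xi_i(y),w)$ over a neighbourhood of $y_i$. Then $\iota^*\omega$ agrees with $\sigma+dq\wedge dp$ over these neighbourhoods and at all points of $\overline P\times\{0\}$.

Moser's argument, using the primitive obtained by radial integration in $w$, corrects $\iota$ to a symplectic immersion $\iota_1$ near $\overline P\times\{0\}$. It does not change $\iota$ over those neighbourhoods. Properties 1 and 2 hold for $\rho$ small and $K$ large. ∎

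## 5. Small twists have no small fragmentation

Let $\mathcal P(r,e)$ be the set of products $\varphi_1\cdots\varphi_m$ of symplectomorphisms of $M$, with $m$ arbitrary, such that
$$\operatorname{diam}\operatorname{supp}\varphi_i<r\ \text{ for all }i,\qquad\sum_i\|\varphi_i\|<e .$$
Write $\mathcal P(r)=\mathcal P(r,r)$. Closures are taken in $\mathrm{Homeo}(M)$.

**Proposition 5.1.** *There are $r>0$ and a sequence $a_n\to0$ in $\mathcal A$ such that each $\tau(a_n)$ is a Hamiltonian diffeomorphism outside $\overline{\mathcal P(r)}$.*

We will pull a fragmentation back by $\iota_0$ and $\iota_1$, take the quotient of the two pull-backs, and push the result forward by $j$. We begin with the push-forward.

Give $P$ the flat metric pulled back by $j$. Fix compact sets $K',K''\subset P$ with $K\subset\operatorname{int}K'$ and $K'\subset\operatorname{int}K''$.

### Pushing forward a small map

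By compactness there are $\kappa>0$ and $d\ge1$ with the following property. For each $x\in\mathbb R^2$, at most $d$ components of $j^{-1}(B(x,\kappa))$ meet $K'$, and $j$ maps each of them diffeomorphically onto $B(x,\kappa)$. Call these components *sheets*. Since $(j,\ell)$ is injective, the height $\ell$ orders the sheets totally.

Let $F$ be a compactly supported symplectomorphism of $P\times\mathbb R^2$, supported in $K'\times\mathbb R^2$, with $d\|F\|<\kappa/4$. Transporting $F$ from the $i$-th sheet by $j\times\mathrm{id}$ gives a symplectic embedding $F_i$ of $B(x,3\kappa/4)\times\mathbb R^2$ into $\mathbb R^4$. Define
$$j_*F=F_l\circ\cdots\circ F_1\quad\text{on }B(x,\kappa/2)\times\mathbb R^2,\tag{4}$$
where the $l\le d$ sheets are taken in order of height.

These local definitions agree. To compute (4) at $(x',w)$, only points over $B(x',\kappa/4)$ are used. So the value is the ordered product over those components of $j^{-1}(B(x',\kappa/2))$ that meet $K'$, since all other factors act trivially. This description does not involve $x$.

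The map $j_*F$ is a symplectic local diffeomorphism, and it satisfies
$$\|j_*F\|\le d\|F\|,\qquad\operatorname{supp}j_*F\subset(j\times\mathrm{id})(\operatorname{supp}F).\tag{5}$$
Two points with the same image are at distance less than $\kappa/2$. They therefore lie in one domain of (4), where $j_*F$ is injective. Being injective and compactly supported, $j_*F$ is a symplectomorphism of $\mathbb R^4$.

### Proof of Proposition 5.1

**Constants.** Put $V=P\times Q_{8\rho}$ and $L=K''\times\overline Q_{6\rho}$. Choose $\delta>0$ so small that:

* $3d\delta<\min(\rho,\kappa/4)$;
* the $3\delta$-neighbourhoods of $K$ and $K'$ lie in $K'$ and $K''$ respectively;
* the $\delta$-neighbourhood of $L$ is relatively compact in $V$;
* $\iota_0$ and $\iota_1$ are injective on each $\delta$-ball centred in $L$.

By compactness there are $\Lambda$ and $r>0$ such that, for $b\in\{0,1\}$ and $z\in L$, the map $\iota_b$ has a $\Lambda$-Lipschitz local inverse $s_{b,z}$ on $B(\iota_b(z),2r)$ taking $\iota_b(z)$ to $z$. Decrease $r$ so that $2\Lambda r<\delta$.

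**Pulling back one factor.** Let $\varphi$ be a symplectomorphism whose support has diameter less than $r$. Choose an open ball $O$ of radius $r$ containing its support. If a component of $\iota_b^{-1}(O)$ contains a point $z\in L$, then it equals $s_{b,z}(O)$. It therefore has diameter less than $\delta$ and is mapped diffeomorphically onto $O$. There are finitely many such components.

Let $\varphi^{(b)}$ be the lift of $\varphi$ on each of these components, and the identity elsewhere. This is a symplectomorphism of $V$, supported in the $\delta$-neighbourhood of $L$, with
$$\|\varphi^{(b)}\|\le\Lambda\|\varphi\|,\qquad\iota_b\circ\varphi^{(b)}=\varphi\circ\iota_b\ \text{ on }L .$$

Moreover, $\varphi^{(0)}=\varphi^{(1)}$ at every point at distance greater than $\delta$ from $K\times Q_{8\rho}$. Indeed, a selected component through such a point lies in the region where $\iota_0=\iota_1$, so it is selected for both immersions.

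**Pulling back a product.** For $\psi=\varphi_1\cdots\varphi_m\in\mathcal P(r)$, put
$$\Psi_b=\varphi_1^{(b)}\cdots\varphi_m^{(b)},\qquad F=\Psi_0^{-1}\Psi_1 .$$
Every partial product in $\Psi_b$ moves points by less than $\Lambda r<\delta/2$. So $\Psi_0=\Psi_1$ at distance greater than $2\delta$ from $K\times Q_{8\rho}$. Hence
$$\operatorname{supp}F\subset K'\times Q_{7\rho},\qquad\|F\|<\delta.\tag{6}$$
If the $\delta$-ball around $z$ lies in $L$, then $\iota_b\Psi_b(z)=\psi\iota_b(z)$. Injectivity of $\iota_b$ on that ball gives
$$\Psi_b(z)=s_{b,z}\big(\psi(\iota_b(z))\big).\tag{7}$$

**Applying Theorem C.** Let $D\subset\mathbb R^2$ be an open round disc containing $j(P)$, and let $A$ be its area. Take $\varepsilon<\varepsilon_0$ so small that Lemma 4.2(2) holds, and that the discs $\Delta_i(\varepsilon)$ lie in $K$, have diameter less than $\delta$, and are embedded disjointly by $j$.

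Choose a smooth function $\beta$ on $[0,\infty)$, constant near $0$ and supported in $[0,\varepsilon)$, such that
$$N\int_0^\varepsilon\beta(s)\,ds>400A\rho^2.\tag{8}$$
Let $g=\tau(\beta')$, the time-one map of the Hamiltonian $\beta\circ I$. We claim that $g\notin\overline{\mathcal P(r)}$.

Let $f_P$ be the time-one map of the Hamiltonian on $P$ that equals $\beta(\pi|\xi_i|^2)$ on $\Delta_i(\varepsilon)$ and vanishes elsewhere. Let $f\in\mathrm{Ham}_c(D)$ be obtained by transporting these $N$ twists by $j$. Then
$$g\,\iota_0=\iota_0,\qquad g\,\iota_1=\iota_1\circ(f_P\times\mathrm{id}),\qquad\mathrm{Cal}(f)=N\int_0^\varepsilon\beta .$$

Suppose that $\psi_n\in\mathcal P(r)$ converge to $g$, and form the corresponding maps $\Psi_{b,n}$ and $F_n$. By (7), $\Psi_{0,n}\to\mathrm{id}$ and $\Psi_{1,n}\to f_P\times\mathrm{id}$ uniformly on the $\delta$-neighbourhood of $K'\times Q_{5\rho}$. Using $\Psi_{0,n}F_n=\Psi_{1,n}$ and (6), we conclude that $F_n\to f_P\times\mathrm{id}$ uniformly on $P\times Q_{5\rho}$.

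Put $G_n=j_*F_n$. By (5) and (6), $G_n$ is compactly supported in $D\times Q_{10\rho}$ and moves points by less than $\rho$. Formula (4) has at most $d$ factors, so $G_n\to f\times\mathrm{id}$ uniformly on $D\times Q_{3\rho}$. Theorem C now contradicts (8), which proves the claim.

The numbers $r,\rho,A,N$ do not depend on $\varepsilon$. As $\varepsilon\to0$, the functions $\beta'$ tend to $0$ in $\mathcal A$, because their supports leave every compact subset of $(0,\varepsilon_0]$. This gives the required sequence. ∎

## 6. Proof of Theorem A

The next lemma passes from arbitrary fragmentations to small ones. Its category argument is the one familiar from the open mapping theorem.

**Lemma 6.1.** *Let $\Gamma$ be a Polish group, let $\phi:\Gamma\to\overline{\mathrm{Ham}}(M)$ be a continuous homomorphism, and let $r>0$. If $\phi^{-1}(\mathrm{Frag}_{r/10}(M))$ is not meagre, then $\phi^{-1}\big(\overline{\mathcal P(r)}\big)$ is a neighbourhood of the identity.*

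*Proof.* We first prove the following statement.

$(*)$ *Let $b\in\overline{\mathrm{Ham}}(M)$, let $U$ be open with $\operatorname{diam}U<r/2$, and let $e>0$. Then $bub^{-1}\in\overline{\mathcal P(r,e)}$ for every $u\in\overline{\mathrm{Ham}}(U)$ close enough to the identity.*

Write $b=\zeta c$, with $\zeta\in\mathrm{Ham}(M)$ and $\|c\|<r/8$. By smooth fragmentation, $\zeta=\zeta_l\cdots\zeta_1$ with $\operatorname{diam}\operatorname{supp}\zeta_i<r/2$.

Approximating $c$ and $u$, we see that $cuc^{-1}$ is a limit of symplectomorphisms $\varphi_0$ whose supports have diameter less than $r$. Their norms are as small as we like if $u$ is close enough to the identity. Put $\varphi_i=\zeta_i\varphi_{i-1}\zeta_i^{-1}$. Then
$$\zeta\varphi_0\zeta^{-1}=(\varphi_l\varphi_{l-1}^{-1})\cdots(\varphi_1\varphi_0^{-1})\,\varphi_0 .$$
The factor $\varphi_i\varphi_{i-1}^{-1}=\zeta_i\circ(\varphi_{i-1}\zeta_i^{-1}\varphi_{i-1}^{-1})$ is supported in $\operatorname{supp}\zeta_i\cup\varphi_{i-1}(\operatorname{supp}\zeta_i)$. The $\zeta_i$ are fixed, so all the $\|\varphi_i\|$ tend to zero with $\|\varphi_0\|$. Hence $\zeta\varphi_0\zeta^{-1}\in\mathcal P(r,e)$ when $\|\varphi_0\|$ is small. This proves $(*)$.

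Choose finitely many open sets of diameter less than $r/2$ such that every set of diameter less than $r/10$ lies in one of them. There are countably many finite sequences of these sets. So for some such sequence $U_1,\dots,U_m$, the space
$$Z=\Big\{(g,c_1,\dots,c_m)\in\Gamma\times\prod_i\overline{\mathrm{Ham}}(U_i):\ \phi(g)=c_1\cdots c_m\Big\}$$
has non-meagre projection to $\Gamma$.

The space $Z$ is second countable. The union of its basic open sets with nowhere dense projection therefore has meagre projection. So there is a point $(g,c_1,\dots,c_m)\in Z$ all of whose neighbourhoods have somewhere dense projection.

Put $b_i=c_1\cdots c_{i-1}$. For two points $(g',(u_ic_i)_i)$ and $(g'',(v_ic_i)_i)$ of $Z$, we have
$$\phi(g'g''^{-1})=\Big(\prod_ib_iu_ib_i^{-1}\Big)\Big(\prod_ib_iv_ib_i^{-1}\Big)^{-1}.$$
By $(*)$ with $e=r/(2m)$, this lies in $\overline{\mathcal P(r)}$ whenever both points are in a small enough neighbourhood of $(g,c_1,\dots,c_m)$.

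Let $B\subset\Gamma$ be the projection of that neighbourhood. Since $\overline B$ has interior, the closure of $BB^{-1}$ is a neighbourhood of the identity. It is contained in the closed set $\phi^{-1}\big(\overline{\mathcal P(r)}\big)$. ∎

*Proof of Theorem A.* Smooth fragmentation gives $\mathrm{Ham}(M)\subset\mathrm{Frag}(M)$.

To prove normality, let $b\in\mathrm{Sympeo}(M)$ and $r>0$. Choose $s>0$ such that $b$ maps sets of diameter less than $s$ to sets of diameter less than $r/2$. Let $\operatorname{diam}U<s$, and let $U'$ be the $r/8$-neighbourhood of $b(U)$. Every symplectomorphism close enough to $b$ conjugates $\mathrm{Ham}_c(U)$ into $\mathrm{Ham}_c(U')$. Passing to limits gives $b\,\mathrm{Frag}_s(M)\,b^{-1}\subset\mathrm{Frag}_r(M)$. Since $b$ and $r$ were arbitrary, $\mathrm{Frag}(M)$ is normal.

Now take $r$ and $a_n$ from Proposition 5.1. We have $\tau(a_n)\to\mathrm{id}$ and $\tau(a_n)\notin\overline{\mathcal P(r)}$. Lemma 6.1, applied to the identity map of the Polish group $\overline{\mathrm{Ham}}(M)$, shows that $\mathrm{Frag}_{r/10}(M)$ is meagre. Hence so is $\mathrm{Frag}(M)$.

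Applied to $\tau$, the same lemma shows that $\tau(a)\notin\mathrm{Frag}(M)$ for all $a$ in a residual subset of $\mathcal A$. For such an $a$, the map $t\mapsto\tau(ta)$ is the required one-parameter subgroup.

Each of the three groups named at the end of the theorem contains $\mathrm{Ham}(M)$ and $\tau(a)$. Its intersection with $\mathrm{Frag}(M)$ is therefore a nontrivial proper normal subgroup. ∎

## 7. Proof of Theorem B

Let $\Sigma$ be a closed connected symplectic surface in the open manifold $M$. Define $I$, $\mathcal A$ and $\tau$ as in Section 4.

For a relatively compact open set $W\supset\{I\le\varepsilon_0\}$, define $\mathrm{Frag}_r(W)$ and $\mathrm{Frag}(W)$ using only open sets $U\subset W$. As in Section 6, $\mathrm{Frag}(W)$ contains $\mathrm{Ham}_c(W)$ and is normal in $\overline{\mathrm{Ham}}(W)$. These groups increase with $W$, so their union is a nontrivial normal subgroup of $\overline{\mathrm{Ham}}_c(M)$. Since $M$ has a countable exhaustion, it suffices to show that $\tau^{-1}(\mathrm{Frag}(W))$ is meagre for each $W$.

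Define $\mathcal P(r)$ using only factors supported in $W$. Lemma 6.1 holds for $\overline{\mathrm{Ham}}(W)$ with the same proof. It remains to prove Proposition 5.1 in this setting. We use a single immersed surface whose boundary lies outside $\overline W$.

Choose a compact connected domain $M_0$ with smooth boundary whose interior contains $\overline W$. The class of $\Sigma$ is nonzero in $H_2(M_0;\mathbb Q)$, because $\Sigma$ has positive area. By Lefschetz duality, some class in $H_2(M_0,\partial M_0;\mathbb Z)$ has intersection number $N>0$ with $\Sigma$.

After adding tubes, we can represent this class by a map $u$ from a compact connected oriented surface $\overline P$ with nonempty boundary, meeting $\Sigma$ at exactly $N$ points $y_i$. Near these points we may assume that $u$ parametrizes positively oriented normal discs in adapted charts.

Extend $u$ to a slightly larger open surface, and choose an area form $\sigma'$ on it that equals $u^*\omega$ near the $y_i$. The form $\sigma'-u^*\omega$ is exact, and it has a primitive vanishing near the $y_i$. Cut this primitive off outside $\overline P$ and apply Lemma 4.1. We get a symplectic immersion $v$ of $\overline P$ that equals $u$ near the $y_i$, meets $\Sigma$ nowhere else, and maps the boundary outside $\overline W$.

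Choose $(j,\ell)$ as in Lemma 4.2, scaled so that $\int\sigma=\int v^*\omega$. By Moser's theorem, we may reparametrize $v$ so that $v^*\omega=\sigma$ and the points $j(y_i)$ are distinct. The normal bundle of $v$ is trivial, because $\overline P$ has boundary. After shrinking $P$ slightly, the last step of Lemma 4.2 gives a symplectic immersion $\iota_1:P\times Q_{8\rho}\to M$. It has property 2 of that lemma, and it maps $(P\setminus K)\times Q_{8\rho}$ outside $W$ for some compact set $K$.

Now repeat the proof of Proposition 5.1 with $\Psi_0=\mathrm{id}$. Every factor $\varphi_i^{(1)}$ is supported in $\iota_1^{-1}(W)\subset K\times Q_{8\rho}$, so (6) holds for $F=\Psi_1$. The rest of the proof is unchanged. ∎
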